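\documentclass[11pt]{article}

\usepackage{fullpage, amsmath, amsthm, amssymb, microtype}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb{F}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Samp}{\mathsf{Samp}}

\title{Sums of Squares, Certified Pseudorandom Generators,\\ and the Optimality of Nisan's Seed Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a generator has a low-degree sum-of-squares proof that it fools, or merely hits, read-once branching programs of width and length $n$. We prove that its seed length is $\Omega(\log^2 n)$. Nisan's seed length is therefore optimal among all such generators, explicit or not. The bound holds up to degree $2^{\log^{1/3} n}$, whereas the Impagliazzo--Nisan--Wigderson generator has a proof of degree $1$. It holds even when the proof is given the program's entire graph, so that every transition probability is known and only the edge labels are unknown.

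For width $w$, length $\log^{200} w \leq n \leq w$, and degree $w^{1/21}$, we prove the lower bound
\[
\Omega\left(\frac{\log n \log w}{\log \log w}\right).
\]
When $\log n \leq \log^{1 - \Omega(1)} w$, this matches the generator of Nisan, Zuckerman, and Armoni, which we show has a proof of that degree.

Consequently, any generator that recovers the recent theorem $\mathbf{L} = \mathbf{BPL}$ by enumeration of seeds, or even recovers the Saks--Zhou theorem, needs a correctness proof that lies outside this system.
\end{abstract}

\section{Introduction}

\subsection{Derandomization without pseudorandom generators}

On a fixed input, a randomized logspace algorithm is a \emph{read-once branching program} of polynomial width and length. A random function with seed length $O(\log n)$ fools all such programs, and the classical plan for proving $\mathbf{L} = \mathbf{BPL}$ was to find an explicit one. That plan has been stuck at seed length $O(\log^2 n)$ since the work of Nisan \cite{nis92} and of Impagliazzo, Nisan, and Wigderson (INW) \cite{inw94}. Hitting set generators and weighted generators achieve a better dependence on the error \cite{bcg20, hz20, hoz21}, but they too spend $\log^2 n$ bits. When the width $w$ is far larger than the length, the extractor-based generators of Nisan and Zuckerman \cite{nz96} and Armoni \cite{arm98, knw08} save a factor of $\log \log w$.

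Algorithms that inspect the program have gone much further. Saks and Zhou \cite{sz99} simulated $\mathbf{BPL}$ in space $O(\log^{3/2} n)$. Hoza and Umans \cite{hu17} asked whether every such derandomization can be matched by a generator. They proved that a positive answer would put $\mathbf{BPL}$ in space $\log^{1 + \alpha} n$ for every $\alpha > 0$, and they proposed using derandomization assumptions as a tool for building generators. A recent preprint of OpenAI \cite{ope26} proves $\mathbf{L} = \mathbf{BPL}$ without constructing a generator. What remains of the question is the generator problem itself, which is still open \cite{cdg26}. (Our proofs do not use \cite{ope26}.)

In this work, we show that the two known seed lengths are \emph{exactly the limits of a broad method of proof}. Informally, no generator can beat them if its correctness follows from eigenvalue bounds, the Cauchy--Schwarz inequality, and reasoning about a moderate number of runs of the program at a time. This remains so if the analysis may use the exact transition probabilities of the program, which is more than a derandomization algorithm would supply. Our results should be compared with the following barriers.
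\begin{itemize}
\item Hoza, Pyne, and Vadhan \cite{hpv24} showed that an analysis of the INW generator that uses only the spectral gaps of its expanders requires seed length $\Omega(\log n \log(w/\epsilon))$. Hoza and Lv \cite{hl25} proved a limitation for sums of INW generators. These results concern particular constructions, while ours concern every construction.
\item The closest precedent is an earlier result of Hoza, Pyne, and Vadhan \cite{hpv21}: every generator that fools \emph{unbounded-width} permutation programs with one accepting state has seed length $\widetilde{\Omega}(\log n \log(1/\epsilon))$. We borrow the idea of locating a scale at which part of the output nearly determines the rest. Their distinguisher is a real program with enough memory to store that part, so their bound does not constrain arguments that exploit bounded width, such as that of Nisan and Zuckerman.
\item Austrin and Risse \cite{ar23} showed that low-degree sum-of-squares proofs cannot establish circuit lower bounds, by embedding an expanding system of parity equations in the circuit. We follow the same broad strategy. In our setting the system \emph{can} prove the desired statement once the seed is long enough, and the task is to find the threshold.
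\end{itemize}

\subsection{Certified generators}

A branching program consists of a layered \emph{graph} and a \emph{labeling} of its edges by bits. The acceptance probability depends only on the graph. A generator has to work for every labeling. We fix the graph and ask for a proof of the latter fact.

The basic facts available to a proof are of the form ``starting at vertex $v$ and reading the string $\sigma$, the program reaches $v'$.'' The string may be arbitrarily long. A \emph{certificate of degree $D$} establishes an inequality by writing the difference of its two sides as a sum of squares of degree-$D$ polynomials in these facts. We place no limit on the size of the certificate or on the complexity of finding it.

Let $s_D(n, w)$ be the least seed length of a generator that has a degree-$D$ hitting certificate for every graph of length $n$ and width $w$ with acceptance probability at least $1/2$. For every fixed $\delta > 0$, we prove
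\begin{align*}
s_D(n, n) &= \Theta(\log^2 n) && \text{for } 1 \leq D \leq 2^{\log^{1/3} n}, \\
s_D(n, w) &= \Theta\left(\frac{\log n \log w}{\log \log w}\right) && \text{for } D = \lfloor w^{1/21} \rfloor \text{ and } \log^{200} w \leq n \leq 2^{\log^{1 - \delta} w}.
\end{align*}
The same answers hold for pseudorandom generators and weighted generators with constant error. At $w = n$ and degree $n^{1/21}$, we get $\Omega(\log^2 n / \log \log n)$, and we do not know whether the $\log \log n$ is necessary.

These are lower bounds on proofs. We neither construct a better generator nor show that explicit ones fail to exist. In particular, rank arguments over finite fields and counting arguments over all programs are not covered.

\subsection{Proof techniques}

Given a generator with a short seed, we build a graph that almost always accepts. We then build a \emph{pseudoexpectation} over its labelings: a linear functional that low-degree proofs cannot tell from a true expectation, and according to which every output of the generator is rejected. There are three steps.
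\begin{enumerate}
\item \emph{Find a window where entropy stalls.} The output has entropy at most $s$ and there are $\log n$ scales. So some interval consists of polylogarithmically many blocks, a typical one of which determines the whole interval up to $O(s \log \log w / \log n)$ bits.
\item \emph{Hash the window.} The program runs a random automaton on the window. After each block it looks up its current state in a table, and it checks a parity equation on the entries it finds. The table affects only the labeling. We show that a noticeable fraction of the generator's outputs give an \emph{expanding} system of equations.
\item \emph{Pretend to solve the system.} By the theorem of Grigoriev \cite{gri01} and Schoenebeck \cite{sch08}, low-degree proofs cannot refute an expanding system. Repeating on many disjoint intervals catches every output.
\end{enumerate}

The difficulty is in the second step. The hash must itself be a read-once program, so its collisions are far from independent: two paths that merge once may carry many strings together for a long time. We handle this by subsampling the strings at every rate. The conclusion is that strings which collide usually agree on the preceding block.

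That argument gives the bound $\log n \log w / \log \log w$. To remove the denominator when $w = n$, we apply it a second time, to show that colliding strings usually agree on a much longer stretch. There are few such stretches, and a separate thinning argument makes agreement on them rare.

\section{Formal statement of main results} \label{sec:statement}

Logarithms are base $2$, and $H$ denotes Shannon entropy.

\begin{defn}
A \emph{$(w, n)$-graph} $\Gamma$ is a directed multigraph with layers $0, \dots, n$ of at most $w$ vertices each, a start vertex in layer $0$, and a set of accepting vertices in layer $n$. Every vertex before layer $n$ has two outgoing edges to the next layer. Let $p(\Gamma)$ be the probability that a random walk from the start vertex accepts. A \emph{labeling} $B$ assigns the labels $0$ and $1$ to the two edges leaving each vertex. It computes a function $B \colon \{0, 1\}^n \to \{0, 1\}$, whose mean is $p(\Gamma)$.
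\end{defn}

\begin{defn}
Fix $\Gamma$. A \emph{query} is a pair $(v, \sigma)$, where $v$ is a vertex in some layer $i$ and $\sigma$ is a string of length at most $n - i$. Its answer is the vertex reached from $v$ by reading $\sigma$. For each query and each vertex $v'$, there is a \emph{variable}, which is the indicator that the answer is $v'$. A \emph{degree-$D$ polynomial} is a real function of the labeling that can be written as a polynomial of degree at most $D$ in the variables. We write $f \succeq_D g$ if $f - g$ equals, on every labeling, a sum of squares of degree-$D$ polynomials.
\end{defn}

For each string $x$, the value $B(x)$ is a degree-$1$ polynomial.

\begin{defn}
Let $G \colon \{0, 1\}^s \to \{0, 1\}^n$. We say that $G$ \emph{$\epsilon$-fools $\Gamma$ in degree $D$} if, for both signs,
\[
\epsilon \succeq_D \pm \Big(\E_x[B(G(x))] - p(\Gamma)\Big).
\]
A \emph{degree-$D$ hitting certificate} for $(G, \Gamma)$ is a list of degree-$D$ polynomials $q_x$ such that
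\begin{equation} \label{eqn:certificate}
\sum_{x \in \{0, 1\}^s} q_x \cdot B(G(x)) \succeq_D 1.
\end{equation}
\end{defn}

A hitting certificate proves that every labeling accepts some output of $G$. If $G$ $\epsilon$-fools $\Gamma$ in degree $D$ and $p(\Gamma) > \epsilon$, then there is a hitting certificate with constant $q_x$. The same is true if the seeds carry arbitrary real weights. So it is enough to rule out hitting certificates. Here are some examples of what the definitions allow.
\begin{enumerate}
\item Any positive semidefinite quadratic form in degree-$D$ polynomials is $\succeq_D 0$. This covers Cauchy--Schwarz and the expander mixing lemma.
\item Any nonnegative function of the answers to $D$ queries is $\succeq_D 0$, because its square root is a degree-$D$ polynomial. This covers the defining property of any sampler whose domain has size at most $D$, however that property was proved.
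\item Any number computed from $\Gamma$, such as the probability of walking from one vertex to another, is a constant. Polynomial identities that hold for all labelings are free.
\item For $D \geq nw$, every true inequality has a proof, since $nw$ queries determine the labeling. At that degree, a random generator with seed length $O(\log(nw))$ has certificates.
\end{enumerate}

We now state the main results.

\begin{thm} \label{thm:nisan}
There is a constant $\eta > 0$ such that the following holds for all sufficiently large $n$. Let $G \colon \{0, 1\}^s \to \{0, 1\}^n$ be any function with $s \leq \eta \log^2 n$. Then there is an $(n, n)$-graph $\Gamma$ with $p(\Gamma) \geq 1 - n^{-1/11}$ such that $(G, \Gamma)$ has no hitting certificate of degree at most $2^{\log^{1/3} n}$.
\end{thm}

\begin{thm} \label{thm:armoni}
There is a constant $\eta > 0$ such that the following holds for all sufficiently large $w$ and all $n$ with $\log^{200} w \leq n \leq w$. Let $G \colon \{0, 1\}^s \to \{0, 1\}^n$ be any function with
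\[
s \leq \eta \cdot \frac{\log n \log w}{\log \log w}.
\]
Then there is a $(w, n)$-graph $\Gamma$ with $p(\Gamma) \geq 1 - n^{-1/11}$ such that $(G, \Gamma)$ has no hitting certificate of degree at most $w^{1/21}$.
\end{thm}

The matching upper bounds are in Section~\ref{sec:upper}. Until then, we use the parameters of Figure~\ref{fig:parameters}. We assume that $w$ is sufficiently large, $L^{200} \leq n \leq w$, $s \leq L^2$, and $D$ is an integer with $1 \leq D \leq w^{1/21}$. We only need $2^s$ to be an upper bound on the number of seeds, so $s$ need not be an integer. Implied constants are absolute; in particular, they do not depend on $\eta \leq 1$.

\begin{figure}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|l|}
\hline
Parameter & Role \\
\hline
$L = \log w$ & Memory of the program \\
$\ell = \lfloor n^{1/10} \rfloor$ & Number of regions, and length of each \\
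$w_0 = \lceil \sqrt{w} \rceil$ & Number of hash states \\
$r = \lceil 2 \log \ell \rceil$ & Number of bits in a table entry \\
$M = 8D$ & Size of the sets that must expand \\
\hline
\end{tabular}
\caption{The parameters shared by the two lower bounds.} \label{fig:parameters}
\end{figure}

\section{The checker model} \label{sec:checker}

In this section, we reduce both theorems to a combinatorial statement.

\begin{defn}
A \emph{sequence of blocks} in $[\ell]$ assigns to each block a nonempty set of \emph{head} positions and a set of $r$ \emph{tail} positions. Each head precedes its own tail, and each tail precedes the next head. Other positions are ignored. A \emph{checker} is a sequence of $T \geq 1$ blocks together with a function $h_i \colon [w_0] \times \{0, 1\} \to [w_0]$ for each head position $i$.

On input $x \in \{0, 1\}^\ell$, the checker starts in state $1$ and applies $h_i(\cdot, x_i)$ at each head position $i$. The \emph{cell} $c_\tau(x)$ is the pair consisting of $\tau$ and the state after the head of block $\tau$. A \emph{table} $y$ assigns a vector in $\F_2^r$ to each cell. The \emph{equation of $x$}, with the table as its unknown, is
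\[
\sum_{\tau = 1}^T y[c_\tau(x)] = \sum_{\tau = 1}^T \mathrm{tail}_\tau(x),
\]
where $\mathrm{tail}_\tau(x) \in \F_2^r$ is the restriction of $x$ to the tail of block $\tau$. The checker \emph{captures} a set of strings if, among their equations, any $m \leq M$ distinct ones mention at least $\frac{3}{4} T m$ cells in total.
\end{defn}

\begin{lem} \label{lem:reduction}
Suppose that for every distribution on $\{0, 1\}^\ell$ with support size at most $2^s$, some checker captures a set of probability at least $\ell^{-1/2}$. Then for every generator $G$ with at most $2^s$ seeds and output length $n$, there is a $(w, n)$-graph $\Gamma$ with $p(\Gamma) \geq 1 - n^{-1/11}$ such that $(G, \Gamma)$ has no degree-$D$ hitting certificate.
\end{lem}

The pseudoexpectation in the proof is that of Grigoriev \cite{gri01} and Schoenebeck \cite{sch08}. We include its short analysis.

\begin{proof}
\emph{The graph.} Divide the first $\ell^2$ positions into $\ell$ regions of length $\ell$. For each region in turn, apply the hypothesis to the contents of that region under a uniformly random seed that has not yet been captured. Stop when no seed is left. This happens within $\ell$ steps, since $2^s (1 - \ell^{-1/2})^\ell \leq 2^s e^{-\sqrt{\ell}} < 1$.

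A vertex of $\Gamma$ stores a hash state, a register in $\F_2^r$, and a flag. The width is $2^{r + 1} w_0 \leq w$. At a head position $i$, the two edges apply $h_i(\cdot, 0)$ and $h_i(\cdot, 1)$ to the hash state. At the $j$th position of a tail, one edge flips bit $j$ of the register and the other does not. At all other positions, both edges preserve the stored data. The last step of a region with a checker also raises the flag if the register is zero, and then resets the hash state to $1$ and the register to zero. The start vertex has these same values and a lowered flag. The graph accepts if the flag is never raised. A random walk has a uniform register at the end of each such region, so $p(\Gamma) \geq 1 - \ell 2^{-r} \geq 1 - n^{-1/11}$.

Given a table $y$ for each region, label $\Gamma$ as follows. Head edges get their natural labels. At the $j$th position of a tail, with current cell $c$, the edge that does not flip gets the label $y[c]_j$. The remaining labels are fixed arbitrarily. This labeling rejects a string exactly when one of its regions satisfies its equation. From now on we consider only these labelings, so polynomials become functions of the tables.

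\emph{One system.} Fix a region and a coordinate $j \in [r]$. Coordinate $j$ of each captured equation $e$ has the form $\langle a_e, y \rangle = b_e$ over $\F_2$, where $a_e$ has Hamming weight $T$. A set $S$ of at most $M$ equations mentions at least $2 \cdot \frac{3}{4} T |S| - T |S|$ cells exactly once. Therefore
\begin{equation} \label{eqn:boundary}
\Big| \sum_{e \in S} a_e \Big| \geq T |S| / 2.
\end{equation}
Let $\chi_a(y) = (-1)^{\langle a, y \rangle}$. Define a linear functional $\pE$ by
\[
\pE[\chi_a] =
\begin{cases}
(-1)^{\sum_{e \in S} b_e} & \text{if } a = \sum_{e \in S} a_e \text{ for some $S$ with } |S| \leq 4D, \\
0 & \text{otherwise.}
\end{cases}
\]
By \eqref{eqn:boundary} and $M = 8D$, the set $S$ is unique when it exists. For $a, a'$ of weight at most $DT$, write $a \sim a'$ if $\pE[\chi_{a + a'}] \neq 0$. Suppose $a \sim a'$ via $S$ and $a' \sim a''$ via $S'$. The set $S \triangle S'$ has size at most $M$, and its sum $a + a''$ has weight at most $2DT$. By \eqref{eqn:boundary}, $|S \triangle S'| \leq 4D$. So $\sim$ is an equivalence relation, and the signs multiply. The matrix $(\pE[\chi_a \chi_{a'}])$ indexed by these vectors is thus block diagonal, with each block of the form $\xi \xi^{\top}$ for a sign vector $\xi$. It is positive semidefinite.

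\emph{All systems.} Now let $\pE$ be the tensor product of these functionals over all regions and coordinates. The hash states visited while answering a query do not depend on the tables. So each variable depends on at most $T$ bits of each system, where $T$ is the number of blocks in that system's checker. Every degree-$D$ polynomial therefore lies in the tensor product of the spaces $\mathrm{span}\{\chi_a : |a| \leq DT\}$. It follows that $(f, g) \mapsto \pE[fg]$ is positive semidefinite on degree-$D$ polynomials.

Fix a seed $x$. We have $B(G(x)) = \prod_k (1 - F_k)$, where $F_k$ indicates that the equation of $G(x)$ in region $k$ is satisfied. The functional $\pE$ factors over this product. In the region that captured $x$, the indicator $F_k$ is a product of $r$ factors $\frac{1}{2}(1 + (-1)^{b_e} \chi_{a_e})$, one from each system, so $\pE[F_k] = 1$. Hence $\pE[B(G(x))^2] = \pE[B(G(x))] = 0$. By Cauchy--Schwarz, $\pE[q \cdot B(G(x))] = 0$ for every degree-$D$ polynomial $q$. Applying $\pE$ to \eqref{eqn:certificate} would give $0 \geq 1$.
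\end{proof}

\section{Collisions in a random automaton} \label{sec:collisions}

Fix a sequence of blocks. A \emph{row} is an assignment of bits to the head positions. Once the functions $h_i$ are chosen, a row traces a path in the layered graph of hash states. An edge of this graph is specified by a position, a state, and a bit, and the cells are the vertices at the ends of the heads. For a nonempty set $C$ of rows, consider the union of their paths. Its number of \emph{merges} is
\[
\mu(C) = \sum_{v \neq \text{root}} (\mathrm{indegree}(v) - 1).
\]

\subsection{Merges are rare}

\begin{lem} \label{lem:merges}
Choose the functions $h_i$ independently and uniformly at random.
\begin{enumerate}
\item For each nonempty set $C$ of at most $M$ rows and each integer $t \geq 0$, $\Pr[\mu(C) \geq t] \leq w_0^{-t/2}$.
\item Fix a family of at most $2^s$ rows, and let $K_1 = \lceil 2(s + 4)/\log w_0 \rceil = O(L)$. With probability at least $9/10$, every nonempty set $C$ of at most $M$ rows from the family has $\mu(C) \leq K_1 |C|$.
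\end{enumerate}
\end{lem}

\begin{proof}
Reveal the endpoints of the edges used by $C$ one at a time, layer by layer. There are at most $M \ell$ steps. Each endpoint is uniform given the past, so it repeats an earlier endpoint in its layer with probability at most $M / w_0$. The number of repetitions is $\mu(C)$. Hence $\Pr[\mu(C) \geq t] \leq (M^2 \ell / w_0)^t$, and $M^2 \ell \leq \sqrt{w_0}$ by our choice of parameters. For the second claim, the failure probability is at most $\sum_{k \geq 1} 2^{sk} 2^{-(s + 4)k} = 1/15$.
\end{proof}

\subsection{From collisions to agreement}

A single merge can be responsible for many collisions. The next lemma shows that a bound on merges is nevertheless useful if it holds for \emph{every} subset of the rows.

\begin{lem} \label{lem:agreement}
Fix the functions $h_i$, integers $K, q \geq 1$, and a set $S$ of $m \leq M$ rows. For each cell $c$, let $A_c \subseteq S$ be a set of rows whose paths visit $c$. Suppose every nonempty $C \subseteq S$ has a partition such that
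\begin{itemize}
\item each part $C'$ satisfies $\mu(C') \leq K |C'|$, and
\item for each cell $c$, the set $C \cap A_c$ lies within one part.
\end{itemize}
Then there are sets $A'_c \subseteq A_c$ such that the rows in $A'_c$ use the same edges throughout the last $q$ blocks up to $c$ (all blocks up to $c$, if there are fewer than $q$), and
\[
\sum_c |A_c \setminus A'_c| \leq 55 \, K q \, m \lceil \log M \rceil.
\]
\end{lem}

\begin{proof}
Divide $A_c$ into classes according to the edges used in those blocks, and let $A'_c$ be a largest class. Say that $C \subseteq S$ \emph{splits} $c$ if it meets two of these classes.

We first show that $C$ splits at most $5Kq|C|$ cells. Consider the union of the paths of one part $C'$. Mark every vertex of indegree at least $2$, and every successor of a vertex of outdegree $2$. Counting edges by their two ends shows that the number of vertices of outdegree $2$ is $\mu(C') - 1$ plus the number of vertices in the last layer. So there are at most $3\mu(C') + 2|C'| \leq 5K|C'|$ marked vertices.

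Suppose two rows of $C'$ lie in different classes of $A_c$. At the last position up to $c$ where their edges differ, both edges enter the same vertex. That vertex is marked, and it lies within the last $q$ blocks. Let $v$ be the last marked vertex on the common path from there to $c$. From $v$ onward, every vertex before $c$ has outdegree $1$, since otherwise its successor would be marked. Therefore $c$ is determined by $v$ and one of $q$ possible block numbers. Summing over the parts proves the claim.

Now fix $j \in \{1, \dots, \lceil \log M \rceil\}$, and form $C$ by keeping each row of $S$ independently with probability $\theta = 2^{-j}$. Consider a cell for which $k = |A_c|$ satisfies $2^{j - 1} < k \leq 2^j$, and let $d = |A_c \setminus A'_c|$. At least $kd/2$ pairs in $A_c$ belong to different classes. Each of them equals $C \cap A_c$ with probability $\theta^2 (1 - \theta)^{k - 2} \geq \theta^2 / e$. Since $k \theta > 1/2$, the cell is split with probability at least $d \theta / (4e) \geq d \theta / 11$. The expected number of split cells is at most $5Kq \theta m$, so the sum of $d$ over these cells is at most $55Kqm$. Finally, sum over $j$. Cells with $|A_c| \leq 1$ contribute nothing.
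\end{proof}

\section{Finding a window where entropy stalls} \label{sec:window}

We use the standard fact that guessing the most likely value of $X$ given $Z$ fails with probability at most $H(X \mid Z)$. It follows from the inequality $1 - p \leq \log(1/p)$.

\begin{lem} \label{lem:window}
Let $X$ be a random string in $\{0, 1\}^\ell$ with support size at most $2^s$, and let $2 \leq J \leq L^5$. There is a sequence of $J$ blocks with the following properties, where $Z_\tau$ is the restriction of $X$ to the head of block $\tau$ and $Z = (Z_1, \dots, Z_J)$.
\begin{enumerate}
\item The average of $H(Z \mid Z_\tau)$ over $\tau \in [J]$ is at most $\beta = 200 \, s \log L / \log n$.
\item There are functions $g_\tau$ such that with probability at least $9/10$, $\mathrm{tail}_\tau(X) = g_\tau(Z_\tau)$ for every $\tau$. When this happens, we say that \emph{the tails are predicted}.
\end{enumerate}
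\end{lem}

\begin{proof}
Cut $[\ell]$ into as many \emph{leaves} as possible, where a leaf consists of $P = \lceil L^8 \rceil$ consecutive chunks of $r$ positions. Since $r \leq L$ and $n \geq L^{200}$, there are at least $n^{1/20}$ leaves. By the chain rule, each leaf has a chunk other than the first whose entropy, given the earlier chunks of that leaf, is at most $s/(P - 1) \leq 1/(10J)$. Call this chunk the tail of the leaf, and call the earlier chunks its head.

Let $k = \lfloor \log n / (100 \log L) \rfloor$, so that $k \geq \log n / (200 \log L)$ and $J^k \leq n^{1/20}$. Build a complete $J$-ary tree on the first $J^k$ leaves. Assign to each node the joint entropy of the heads below it. Along a uniformly random path from the root to a leaf, this quantity drops by at most $s$ in total. So at some internal node, the average drop to a child is at most $s/k \leq \beta$.

Make one block for each child of that node. Its head is the union of the heads below the child, and its tail is the tail of the last leaf below the child. The average drop is the quantity in the first property. The second property follows by a union bound over the $J$ tails.
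\end{proof}

We set up some notation for this window. For a value $z$ of $Z$ and a set $V$ of blocks, let $\pi(z_V) = \Pr[Z_V = z_V]$. Define
\[
d_\tau(z) = \log \frac{\pi(z_\tau)}{\pi(z)} \geq 0, \qquad \text{so that} \qquad \E[d_\tau(Z)] = H(Z \mid Z_\tau).
\]
Each of our checkers will have as its head positions the heads of some set $W$ of blocks, and its tails will be tails of blocks in $W$. Its rows will be values $u$ of $Z_W$, so there are at most $2^s$ of them. The \emph{weight} of $u$ is the probability that $Z_W = u$ and the tails are predicted. All strings counted in the weight of $u$ have the same equation. Thus, to verify the hypothesis of Lemma~\ref{lem:reduction}, it suffices to arrange the following.
\begin{equation} \label{eqn:goal}
\parbox{0.82\textwidth}{There is a family of rows of total weight at least $\ell^{-1/2}$ in which any $m \leq M$ rows together visit at least $\frac{3}{4} T m$ cells.}
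\end{equation}

Given a threshold $\alpha$, say that a block $\tau \in W$ is \emph{light} for $u$ if $\pi(u) \geq 2^{-\alpha} \pi(u_\tau)$. Since $\pi(z_W) \geq \pi(z)$, a block with $d_\tau(z) \leq \alpha$ is light for $z_W$. Two distinct rows are \emph{adjacent} if they agree on some block that is light for both. Among the rows with a given value on $\tau$, the block $\tau$ is light for at most $2^\alpha$. Hence each row is adjacent to at most $J 2^\alpha$ others.

\section{Transforming low entropy into expansion} \label{sec:thinning}

This section is needed only for Theorem~\ref{thm:nisan}. For a set $S$ of $R$-tuples, define its number of \emph{repetitions} by
\[
\rep(S) = \sum_{i = 1}^R \big(|S| - |\{u_i : u \in S\}|\big).
\]

\begin{lem} \label{lem:thinning}
Let $\mathcal{U}$ be a finite set of $R$-tuples with nonnegative weights, and let $\gamma \geq 0$. Suppose that for every nonempty $V \subseteq [R]$, at most $(R/|V|)^\gamma$ members of $\mathcal{U}$ have any given restriction to $V$. Then there is a subfamily with at least a $1/(6 M^R 2^{5\gamma})$ fraction of the weight in which every set $S$ of at most $M$ tuples has $\rep(S) \leq R|S|/10$.
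\end{lem}

The point is that the loss is $2^{O(\gamma)}$, whereas making all coordinates distinct could cost $R^\gamma$. We count the obstructions using a maximum adjacency ordering, a device from the minimum cut algorithm of Nagamochi and Ibaraki \cite{ni92}.

\begin{proof}
Call a nonempty set $C$ \emph{overloaded} if $\rep(C) > \frac{R}{10}(|C| - 1)$. Let $C$ be an inclusion-minimal overloaded set of size $m \leq M$. Necessarily $m \geq 2$. Fix any $u^1 \in C$.

Say that a coordinate of a tuple is \emph{covered} by a set if some member of the set has the same value there. Order the rest of $C$ as $u^2, \dots, u^m$, always choosing a tuple with the most coordinates covered by the tuples already chosen. Let $k_j$ be this number of coordinates for $u^j$. We claim that for every real $k \geq 0$,
\begin{equation} \label{eqn:tail}
|\{j \geq 2 : k_j \leq k\}| \leq 10 k (m - 1) / R.
\end{equation}
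Suppose the left side is $t \geq 1$. Cut the ordering just before each such $j$, producing parts $C_0, \dots, C_t$. By the greedy rule, each tuple outside $C_0$ has at most $k$ coordinates covered by the earlier parts. Therefore $\rep(C) - \sum_i \rep(C_i) \leq k(m - 1)$. On the other hand, $C$ is overloaded and no $C_i$ is, so this difference exceeds $Rt/10$. That proves \eqref{eqn:tail}. In particular, every $k_j$ is positive, and
\[
\sum_{j = 2}^m \ln \frac{R}{k_j} \leq (m - 1) \int_0^\infty \min\{1, 10 e^{-x}\} \, dx = (m - 1)(1 + \ln 10) \leq (m - 1) \ln 32.
\]

Now we count the possible sets $C$, given $u^1$ and $m$. For each $j \geq 2$ and each coordinate, record either an earlier tuple that covers it or the fact that there is none. There are at most $M^{R(m - 1)}$ such records. Given the record and the earlier tuples, there are at most $(R/k_j)^\gamma$ choices for $u^j$. So the number of sets is at most $\Lambda^{m - 1}$, where $\Lambda = M^R 2^{5\gamma}$.

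Keep each tuple independently with probability $1/(3\Lambda)$. Then discard all tuples that lie in a fully kept minimal overloaded set of size at most $M$. Given that a tuple is kept, it is discarded with probability at most $\sum_{m \geq 2} 3^{-(m - 1)} = 1/2$. So some outcome retains a $1/(6\Lambda)$ fraction of the weight. It contains no overloaded set of size at most $M$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:nisan} and~\ref{thm:armoni}}

In both proofs, we fix a distribution $X$ with support size at most $2^s$ and establish \eqref{eqn:goal}. Lemma~\ref{lem:reduction} then gives the theorem. We apply Lemma~\ref{lem:window} with $J = R_0 Q$ and divide the window into $R_0$ \emph{groups} of $Q$ consecutive blocks. We begin with Theorem~\ref{thm:armoni}, which is simpler.

\subsection{Polynomial degree and large width}

\begin{proof}[Proof of Theorem~$\ref{thm:armoni}$]
Let $D = \lfloor w^{1/21} \rfloor$ and $s = \eta L \log n / \log L$, so that $\beta = 200 \eta L$. Let $R_0 = \lceil L \rceil$, $Q = \lceil L^3 \rceil$, and $\alpha = 200 \beta$.

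\emph{Choosing the rows.} Call a group \emph{good} if the average of $H(Z \mid Z_\tau)$ over its blocks is at most $2\beta$. At least half of the groups are good. The entropy of $Z$ given the first good group is at most $2\beta$. By the chain rule, some later good group $I$ satisfies
\[
H(Z_I \mid Z_{<I}) \leq \frac{2\beta}{R_0/2 - 1} \leq \frac{1}{10},
\]
provided $\eta$ is small. Here $Z_{<I}$ denotes the heads of all earlier groups. So there is a function $F$ with $\Pr[Z_I = F(Z_{<I})] \geq 9/10$.

The checker has the $T = Q$ blocks of $I$, except that the heads of all earlier groups are added to the head of its first block. Thus $W$ consists of $I$ and the earlier groups. (Lightness and adjacency still refer to the original blocks.) Take the rows $z_W$ for which $z_I = F(z_{<I})$ and the average of $d_\tau(z)$ over $\tau \in I$ is at most $20\beta$. By Markov's inequality, their total weight is at least $7/10$. For each of them, at least $9/10$ of the blocks of $I$ are light.

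\emph{Choosing the hash.} Two distinct rows $u, u'$ differ before $I$. So if they share a cell, then $\mu(\{u, u'\}) \geq 1$. By Lemma~\ref{lem:merges}, a given row shares a cell with an adjacent row with probability at most $J 2^\alpha w_0^{-1/2}$. This is at most $1/9$ when $\eta$ is small enough that $\alpha \leq L/8$. With probability at least $7/9$, such rows carry at most half of the weight. Fix functions $h_i$ for which this happens and part~2 of Lemma~\ref{lem:merges} holds, and discard those rows. The remaining weight is at least $7/20 \geq \ell^{-1/2}$.

\emph{Expansion.} Let $S$ be a set of $m \leq M$ remaining rows. For each cell $c$, let $A_c$ consist of the rows of $S$ that visit $c$ and for which the block of $c$ is light. Then $\sum_c |A_c| \geq \frac{9}{10} T m$. Apply Lemma~\ref{lem:agreement} with $K = K_1$, $q = 1$, and the trivial partition. The loss is $O(L^2 m) = o(Tm)$. Two distinct rows in $A'_c$ would be adjacent and would share a cell, so $|A'_c| \leq 1$. Hence $S$ visits at least $(\frac{9}{10} - o(1)) T m$ cells, which proves \eqref{eqn:goal}.
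\end{proof}

\subsection{The tight bound for polynomial width}

\begin{proof}[Proof of Theorem~$\ref{thm:nisan}$]
Let $w = n$, $D = \lfloor 2^{L^{1/3}} \rfloor$, and $s = \eta L^2$. Then $\log M = O(L^{1/3})$ and $\beta = 200 \eta L \log L$. Let
\[
R_0 = \lfloor L^{1/2} \rfloor, \qquad Q = \lceil L^2 \rceil, \qquad \alpha = 160 \beta, \qquad \gamma = \frac{4\alpha}{\log R_0} = O(\eta L).
\]

\emph{Choosing the groups.} Call $z$ \emph{typical} if the average of $d_\tau(z)$ over all blocks is at most $4\beta$. With probability at least $1/2$, $Z$ is typical and the tails are predicted. For typical $z$, call a group \emph{good} if the average of $d_\tau(z)$ over its blocks is at most $8\beta$. The set $\mathcal{G}$ of good groups has size at least $R_0/2$. In each good group, at least $19/20$ of the blocks have $d_\tau(z) \leq \alpha$.

Let $W(z)$ be a nonempty subset of $\mathcal{G}$ that maximizes $\pi(z_W) \cdot |W|^\gamma$, where $|W|$ counts groups. It contains a block $\tau$ with $d_\tau(z) \leq \alpha$, so
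\[
\pi(z_{W(z)}) \leq \pi(z_\tau) \leq 2^\alpha \pi(z) \leq 2^\alpha \pi(z_{\mathcal{G}}).
\]
Comparing $W(z)$ with $\mathcal{G}$ now gives
\[
|W(z)| \geq 2^{-\alpha/\gamma} |\mathcal{G}| \geq R_0^{3/4}/2 \geq L^{3/8}/3.
\]
There are at most $2^{R_0}$ possibilities for $W(z)$. So we can fix $W$ such that the rows $z_W$, for typical $z$ with $W(z) = W$, have total weight at least $2^{-R_0 - 1}$. Let $R = |W| \geq L^{3/8}/3$. The checker uses the $T = RQ$ blocks of the groups in $W$. For every row, at least $19/20$ of the blocks in each of these groups are light.

\emph{Thinning the rows.} View a row $u$ as an $R$-tuple, with one coordinate for each group. By the maximality of $W(z)$, every nonempty $V \subseteq W$ satisfies $\pi(u) \geq (|V|/R)^\gamma \pi(u_V)$. So at most $(R/|V|)^\gamma$ rows have any given restriction to $V$. Lemma~\ref{lem:thinning} gives a subfamily in which
\begin{equation} \label{eqn:rep}
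\rep(S) \leq R|S|/10 \qquad \text{whenever } |S| \leq M.
\end{equation}
Its weight is at least
\[
\frac{2^{-R_0 - 1}}{6 M^R 2^{5\gamma}} \geq 2^{-O(L^{5/6}) - O(\eta L)} \geq 2 \ell^{-1/2},
\]
provided $\eta$ is small.

\emph{Choosing the hash.} Call a set of rows \emph{connected} if it induces a connected graph under adjacency. A given row lies in at most $(M J 2^\alpha)^{k - 1}$ connected sets of size $k \leq M$, since such a set can be listed so that each later row is adjacent to an earlier one. Let
\[
K_2 = \left\lceil \frac{2 \log(10 M J 2^\alpha)}{\log w_0} \right\rceil = O(\log L).
\]
By Lemma~\ref{lem:merges}, the probability that a given row lies in a connected set $C$ with $|C| \leq M$ and $\mu(C) > K_2 |C|$ is at most $\sum_{k \geq 1} 10^{-k} = 1/9$. With probability at least $7/9$, such rows carry at most half of the weight. Fix functions $h_i$ for which this happens and part~2 of Lemma~\ref{lem:merges} holds, and discard those rows. The remaining weight is at least $\ell^{-1/2}$.

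\emph{Expansion.} Let $S$ be a set of $m \leq M$ remaining rows. For each cell $c$ outside the first group of $W$, let $A_c$ consist of the rows of $S$ that visit $c$ and for which the block of $c$ is light. For cells in the first group, let $A_c$ be empty. Then
\[
\sum_c |A_c| \geq \tfrac{19}{20} (T - Q) m.
\]
We apply Lemma~\ref{lem:agreement} twice.
\begin{enumerate}
\item Use $K = K_1$, $q = 1$, and the trivial partition to obtain sets $A'_c \subseteq A_c$. The loss is $O(L^{4/3} m)$. The rows in $A'_c$ agree on a block that is light for all of them, so they are pairwise adjacent.
\item Apply the lemma to the sets $A'_c$, with $K = K_2$ and $q = 2Q$. Partition each $C \subseteq S$ into its connected components. This is allowed, since $C \cap A'_c$ is a clique. We obtain sets $A''_c \subseteq A'_c$, and the loss is $O(Q L^{1/3} \log L \cdot m)$.
\end{enumerate}
Since $T \geq Q L^{3/8}/3$, both losses are $o(Tm)$, and so is $Qm$. Therefore $\sum_c |A''_c| \geq (\frac{19}{20} - o(1)) T m$.

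The rows in $A''_c$ agree on the last $2Q$ blocks up to $c$. In particular, they agree on the entire preceding group of $W$. For a fixed block, the sets $A''_c$ are disjoint. So the sum of $|A''_c| - 1$ over the nonempty ones is at most $m$ minus the number of values that $S$ takes on the preceding group. Summing over blocks and using \eqref{eqn:rep},
\[
\sum_{c \,:\, A''_c \neq \varnothing} (|A''_c| - 1) \leq Q \cdot \rep(S) \leq Tm/10.
\]
Hence $S$ visits at least $(\frac{19}{20} - \frac{1}{10} - o(1)) T m \geq \frac{3}{4} T m$ cells. This proves \eqref{eqn:goal}.
\end{proof}

\section{Certificates for the known generators} \label{sec:upper}

The lower bounds are now proved. In this section, we show that they are tight, by checking that the usual analyses of the two generators fit in the proof system. The constructions and the hybrid arguments are due to \cite{inw94} and \cite{nz96, arm98}.

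\begin{prop} \label{prop:upper}
\begin{enumerate}
\item For all $n, w \geq 2$ and $\epsilon \in (0, 1)$, there is an explicit generator with seed length $O(\log n \log(nw/\epsilon))$ that $\epsilon$-fools every $(w, n)$-graph in degree $1$.
\item Fix $\delta, \epsilon \in (0, 1)$. For all sufficiently large $w$ and all $n$ with $\log w \leq n \leq 2^{\log^{1 - \delta} w}$, there is an explicit generator with seed length $O_{\delta, \epsilon}(\log n \log w / \log \log w)$ that $\epsilon$-fools every $(w, n)$-graph in degree $\lfloor w^{1/21} \rfloor$.
\end{enumerate}
\end{prop}

Both generators are defined by trees. When the tree has more than $n$ leaves, we truncate the output, which amounts to padding the graph with layers that ignore their input.

\begin{proof}[Proof of part~$1$]
Let $\lambda = \epsilon/(2nw)$. Let $G_0(x) = x$ on one bit, and let $G_{j + 1}(x, i)$ be $G_j(x)$ followed by $G_j(x')$. Here $x'$ is the $i$th neighbor of $x$ in an explicit regular expander on the seeds of $G_j$. Its degree is a power of two of size $\poly(1/\lambda)$, and its nontrivial eigenvalues are at most $\lambda$ in absolute value. We use $G_{\lceil \log n \rceil}$.

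Visit the internal nodes of the recursion tree in preorder. At each one, replace the random edge $(x, x')$ by an independent pair. There are fewer than $2n$ steps, and the final distribution is uniform. One step changes the acceptance probability by $\sum_v \Delta_v$, where $v$ ranges over the layer in the middle of the node's interval and
\[
\Delta_v = \E_{x, x' \text{ independent}}[f_v(x) g_v(x')] - \E_{(x, x') \text{ an edge}}[f_v(x) g_v(x')].
\]
Here $f_v(x)$ is the probability of reaching $v$ given $x$, and $g_v(x')$ is the probability of accepting from $v$ given $x'$. Each is an average of $\{0, 1\}$-valued degree-$1$ polynomials. For any such average $f = \E[\varphi]$, we have
\[
1 - f^2 = \E[(1 - \varphi)^2] + \E[(\varphi - f)^2] \succeq_1 0.
\]
By the eigenvalue bound, $\frac{\lambda}{2} \E_x[f_v(x)^2 + g_v(x)^2] \mp \Delta_v$ is a positive semidefinite quadratic form in the values of $f_v$ and $g_v$. So $\lambda \succeq_1 \pm \Delta_v$. Summing over vertices and steps completes the proof.
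\end{proof}

\begin{proof}[Proof of part~$2$]
Let $L = \log w$, $m = \lfloor L/22 \rfloor$, $\xi = \epsilon/(4nL)$, and $\rho = \xi/w$. By \cite{zuc97, guv09}, there is an explicit function $\Samp \colon \{0, 1\}^b \times \{0, 1\}^a \to \{0, 1\}^m$, with $b = O(m + \log(1/\rho))$ and $a = O(\log(b/\xi))$, such that for every $g \colon \{0, 1\}^m \to [0, 1]$,
\[
\Pr_X\Big[ \big| \E_y[g(\Samp(X, y))] - \E[g] \big| > \xi \Big] \leq \rho.
\]
Let $K = \lfloor m/a \rfloor = \Omega(L^\delta)$, and let $k$ be least such that $K^k \geq n$. The seed consists of $X_1, \dots, X_k \in \{0, 1\}^b$ and an $m$-bit string for the root of a complete $K$-ary tree of height $k$. A node of height $j \geq 1$ takes $K$ disjoint $a$-bit pieces $y_1, \dots, y_K$ of its string and gives $\Samp(X_j, y_i)$ to its $i$th child. A leaf outputs the first bit of its string. The seed length is $O(kL) = O(L \log n / \log L)$.

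Visit the non-root nodes in preorder, taking children from right to left. At each one, replace its string by a fresh uniform string. There are at most $2K^k \leq 2nL$ steps, and the final distribution is uniform. When we visit a node of height $j - 1$, its string is $\Samp(X_j, y)$ with $y$ uniform and independent of all the other randomness, and all later output bits are uniform and independent.

For a vertex $v$ at the start of this node's interval, let $g_v(\sigma)$ be the probability of accepting from $v$ when the node's string is $\sigma$. Fix $X_1, \dots, X_{j - 1}$. The function $g_v$ does not depend on $X_j$. It is determined by $2^m$ queries, since the probability of accepting from a given vertex on uniform bits depends only on $\Gamma$. Let
\[
e_v = \E[g_v] - \E_y[g_v(\Samp(X_j, y))].
\]
Let $I_v$ indicate that the earlier output bits lead to $v$, and let $N_v$ indicate that $|e_v| > \xi$. The step changes the acceptance probability by $\E[\sum_v I_v e_v]$.

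For each fixing of the $X_i$ and the earlier output bits, $\xi I_v + N_v \mp I_v e_v$ is a nonnegative function of the answers to $2^m + 1$ queries. For each fixing of $X_1, \dots, X_{j - 1}$, the sampler property says that $\rho - \E_{X_j}[N_v]$ is a nonnegative function of the answers to $2^m$ queries. Let $D = 2^m + 1 \leq w^{1/21}$. Both functions are $\succeq_D 0$, by the second example in Section~\ref{sec:statement}. Averaging, and using $\sum_v I_v = 1$, we get
\[
2\xi = \xi + w\rho \succeq_D \pm \E\Big[\sum_v I_v e_v\Big].
\]
Summing over the steps completes the proof.
\end{proof}

\end{document}
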